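\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem*{introdefinition}{Definition}
\newtheorem*{problem}{Problem}
\theoremstyle{plain}
\newtheorem*{hypotheses}{Hypotheses}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{passage}[theorem]{}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}
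\DeclareMathOperator{\tors}{tors}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cball}{\mathbf B}
\newcommand{\oball}{\mathbf U}

\title{Total curvature of negatively curved manifolds. \\
An integral Margulis lemma and bounds for homology, diameter, and homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For closed negatively curved manifolds of dimension $n \geq 3$, we bound the Betti numbers and the number of generators of the fundamental group by a dimensional multiple of the total curvature $\int |\scal|^{n/2}$. For $n \geq 4$, we bound the logarithm of the homological torsion in the same way, show that only finitely many homotopy types occur below any given total curvature, and bound the diameter by a dimensional multiple of $\int |\scal|^{(n-1)/2}$. This removes the pointwise lower curvature bound from the theorems of Gromov and of Bader, Gelander, and Sauer. Nothing is assumed about volume, injectivity radius, or Sobolev constants. The results rest on an $L^p$ estimate, valid for every $p>1$ and every closed nonpositively curved manifold, for the scale at which the universal cover is bi-Lipschitz Euclidean.
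\end{abstract}

\paragraph{MSC-classes 2020} 53C20 (Primary); 53C21, 53C23, 20F67 (Secondary).

\paragraph{Keywords} Negative curvature $\cdot$ total curvature $\cdot$ Margulis lemma $\cdot$ collapsing $\cdot$ Betti numbers $\cdot$ torsion $\cdot$ diameter $\cdot$ finiteness theorem.

\tableofcontents

\section{Introduction}

In this introduction, \emph{$M$ is a closed connected smooth Riemannian manifold of dimension $n \geq 2$ with sectional curvature $K \leq 0$, its universal cover is $X$, and its fundamental group is $\Gamma$}.

\begin{introdefinition}
The \emph{total curvature} of $M$ is the scale invariant number
\[
	\mathbf E(M) = \int_M |\scal|^{n/2}.
\]
\end{introdefinition}

As $K \leq 0$, the function $|\scal|$ is comparable to the norm of the full curvature tensor. The Chern--Gauss--Bonnet formula therefore bounds the Euler characteristic by a dimensional multiple of $\mathbf E(M)$. M.~Gromov's theory \cite{Gro78,BGS85} controls far more of the topology if $K<0$, but it does so in terms of the larger quantity $(\sup |K|)^{n/2} \vol M$. We solve the problem which lies between these two facts.

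\begin{problem}
Do Gromov's theorems on the Betti numbers, the number of homotopy types, and the diameter of closed negatively curved manifolds hold with an integral of the curvature in place of the volume, and without any pointwise lower bound on the curvature?
\end{problem}

\subsection{Homology, homotopy type, and diameter}

Strict negativity of the curvature enters only through the following condition. It holds if $K<0$ and, more generally, if $\Gamma$ is word hyperbolic.

\begin{hypotheses}[Cyclic centralisers]
The manifold $M$ is closed and connected, $K \leq 0$, and the centraliser of each nontrivial element of $\Gamma$ is cyclic.
\end{hypotheses}

\begin{maintheorem}[see \ref{thm:homology}] \label{A}
Suppose $n \geq 3$ and $M$ satisfies the Hypotheses.

Then, with a number $C$ depending only on $n$, the following statements hold.
\begin{enumerate}
	\item For every field $F$, we have $\sum_k \dim H_k(M;F) \leq C\, \mathbf E(M)$.
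	\item The group $\Gamma$ is generated by at most $C\, \mathbf E(M)$ elements.
	\item If $n \geq 4$, then $\sum_k \log \card \tors H_k(M;\mathbf Z) \leq C\, \mathbf E(M)$.
\end{enumerate}
In particular, $\mathbf E(M) \geq 1/C$.
\end{maintheorem}

Under the assumption $-1 \leq K<0$ and with $\vol M$ in place of $\mathbf E(M)$, the lower bound is the theorem of G.~Margulis and E.~Heintze (see \cite[1.3]{Gro78}), the bound on the Betti numbers is due to Gromov (see \cite{BGS85}), and the bound on the torsion is due to U.~Bader, T.~Gelander, and R.~Sauer \cite[Theorem 1.2]{BGS20}.

\begin{maintheorem}[see \ref{thm:finiteness}] \label{B}
Suppose $n \geq 4$ and $E < \infty$.

Then, the $n$ dimensional manifolds $M$ which satisfy the Hypotheses and $\mathbf E(M) \leq E$ fall into finitely many homotopy types. If $n \geq 5$, they fall into finitely many diffeomorphism types.
\end{maintheorem}

For $-1 \leq K<0$ and bounded volume, this is Gromov's finiteness theorem \cite{Gro78}. Without a sign condition, M.~Anderson and J.~Cheeger \cite{AC91} obtain finiteness from the $L^{n/2}$ norm of the curvature; they additionally need two-sided bounds on the Ricci curvature, an upper bound on the diameter, and a lower bound on the volume. Gromov's proposed bound for the simplicial volume by an integral of the scalar curvature is the subject of the preprint \cite{OAI26}. We know of no way to derive Theorem~\ref{A} or Theorem~\ref{B} for $n \geq 4$ from a bound on the simplicial volume.

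\begin{maincorollary}[see \ref{cor:four}] \label{cor1}
Suppose $\chi$ is an integer and $1 \leq \Lambda < \infty$.

Then, there are only finitely many homotopy types of closed connected negatively curved four-manifolds with Euler characteristic $\chi$ such that any two sectional curvatures at the same point have ratio at most $\Lambda$.
\end{maincorollary}

Lowering the exponent by $1/2$ produces a quantity which scales like a length.

\begin{maintheorem}[see \ref{thm:diameter}] \label{C}
Suppose $n \geq 4$ and $M$ satisfies the Hypotheses.

Then, with a number $C$ depending only on $n$, we have
\[
	\diam M \leq C \int_M |\scal|^{(n-1)/2}.
\]
\end{maintheorem}

For $-1 \leq K<0$, Gromov \cite[1.2]{Gro78} proved $\diam M \leq C \vol M$ if $n \geq 8$ and $\diam M \leq C (\vol M)^3$ if $4 \leq n \leq 7$. X.~Qian and R.~Zhang \cite[Theorem 1.7]{QZ26} recently obtained the exponent $1$ for $n \geq 6$ and the exponent $2$ for $n \in \{4,5\}$. They allow singular spaces but retain a lower curvature bound. When specialised to $K \geq -1$, Theorem~\ref{C} gives the exponent $1$ for all $n \geq 4$. The same integral occurs in the diameter estimates of P.~Topping \cite{Top05} and Q.~Zhang \cite{Zha14} for Ricci flow and of X.~Fu and J.-Y.~Wu \cite{FW21} for positive scalar curvature. The constants there depend on a Sobolev-type or Yamabe constant, which is not at our disposal.

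The exponents in Theorems~\ref{A} and~\ref{C} are forced by scaling, and cyclic coverings show that the linear dependence in Theorem~\ref{C} is optimal, see \cite[1.2]{Gro78}. Hyperbolic Dehn filling shows that Theorems~\ref{B} and~\ref{C} and the torsion bound are false for $n=3$, see \cite[\S\,1.4]{BGS20}. Products of hyperbolic surfaces with small flat tori show that none of the three theorems holds without the condition on centralisers. We do not obtain finiteness of diffeomorphism types for $n=4$, and we do not treat noncompact manifolds.

\subsection{The general estimate in nonpositive curvature}

The analytic part of the paper needs no assumption on $\Gamma$.

\begin{introdefinition}[see \ref{def:radius}]
The \emph{Euclidean radius} $\rho(x)$ at $x \in M$ is the supremum of all $r$ such that the ball of radius $r$ in $X$ about a lift of $x$ admits a $2$-bi-Lipschitz map into $\mathbf R^n$.
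\end{introdefinition}

\begin{maintheorem}[see \ref{thm:radius}] \label{D}
Suppose $1<p<\infty$.

Then, with a number $C$ depending only on $n$ and $p$, we have
\[
	\int_M \rho^{-2p} \leq C \int_M |\scal|^p.
\]
\end{maintheorem}

By a theorem of E.~Breuillard, B.~Green, and T.~Tao \cite{BGT12}, the loops at $x$ which are short compared with $\rho(x)$ generate a virtually nilpotent group. In this sense, Theorem~\ref{D} is an integral Margulis lemma. It fails for $p=1$, see \ref{rem:endpoint}. The comparison theory for integral bounds on the Ricci curvature, developed by S.~Gallot \cite{Gal88}, P.~Petersen and G.~Wei \cite{PW97}, and E.~Aubry \cite{Aub08}, operates in the range $p>n/2$. We need the critical exponent $n/2$ and the subcritical exponent $(n-1)/2$. An estimate in the opposite direction, bounding the integral of the scalar curvature under an upper curvature bound, is due to T.~Fujioka \cite{Fuj23}.

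\subsection{The obstacles and their removal}

Three obstacles are absent when the curvature is bounded.
\begin{enumerate}
	\renewcommand{\labelenumi}{(\roman{enumi})}
	\item For $p<n/2$, a ball of small curvature integral may contain smaller balls of arbitrarily complicated geometry.
	\item The integral is taken over $M$, which may be collapsed, whereas $\rho$ concerns $X$, where no upper bound for the volume of balls is known.
	\item The thin part has to be defined with a variable threshold. It is then no longer a union of convex sets, and its components need not be tubes.
\end{enumerate}

For (i), we use that the exponential map of $X$ is nearly isometric on \emph{all} pairs of points once it is so on \emph{most} pairs, see \ref{lem:pairs}. For (ii), we first transfer curvature from $X$ to $M$ only where the geometry is already controlled, see \ref{lem:improve}. We then pass from a scale of order $r/k$ to the scale $r$ by means of the geodesic flow, which preserves the Liouville measure however collapsed $M$ is. Testing a pair of points requires a two dimensional grid, so this step multiplies the volume of the exceptional set by a factor of order $k^2$, see \ref{lem:ascend}. Scaling gains the factor $k^{-2p}$; this accounts for the range $p>1$.

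For (iii), we ignore the interior of the thin part and cover its boundary by balls whose radii have controlled sum. The point is then that, in dimensions $n \geq 4$, a small set in a cyclic quotient of $X$ cannot enclose a large one, see \ref{lem:enclose}. Otherwise, the commutative group law would induce a symmetric multiplication on the sphere $\mathbf S^{n-2}$. The circle has such a multiplication, in accordance with the failure of Theorems~\ref{B} and~\ref{C} for $n=3$.

\section{Notation}

\paragraph{Basic sources} We rely on \cite{BGS85,BH99} for nonpositive curvature and on \cite{Hat02} for algebraic topology.

\paragraph{Conventions} Throughout, $M = X/\Gamma$ is as in the introduction and $\kappa = |\scal|$. Functions on $M$ are identified with $\Gamma$ invariant functions on $X$. Distances are denoted by $d$, closed and open balls by $\cball(x,r)$ and $\oball(x,r)$, and the volume of the Euclidean unit ball by $\omega_n$. We write $d_\gamma(x) = d(x,\gamma x)$ for $\gamma \in \Gamma$. A \emph{chart} on a subset of $X$ is a map $f$ into $\mathbf R^n$ with
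\[
	d(y,z)/2 \leq |f(y)-f(z)| \leq 2\, d(y,z).
\]
Unless stated otherwise, $C$ denotes a positive finite number depending only on $n$, whose value may change from line to line.

\paragraph{Review} We use the following standard facts without further reference.
\begin{enumerate}
	\item The map $\exp_x : T_xX \to X$ is a diffeomorphism which does not decrease distances. Hence, $\vol \cball(x,r) \geq \omega_n r^n$.
	\item Triangles in $X$ satisfy the $\mathrm{CAT}(0)$ comparison. The distance between two geodesics of constant speed is a convex function; balls and the functions $d_\gamma$ are convex.
	\item A finitely supported probability measure on $X$ has a centre of mass. It depends continuously on the weights and lies in each closed ball containing the support.
	\item The group $\Gamma$ is torsion-free. Each $\gamma \neq 1$ translates a geodesic line $c$, an \emph{axis}, on which $d_\gamma$ is minimal. The normal exponential map of $c$ is a diffeomorphism. Geodesic rays issuing orthogonally from $c$ are termed \emph{radial rays}; along them, $\dist(\cdot,c)$ grows at unit rate.
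	\item For a unit vector $v$ at $x$, the operator $R(\cdot,v)v$ has norm at most $\kappa(x)$.
\end{enumerate}

\paragraph{Definitions in the text} The \emph{defect} $\theta$ and the \emph{Euclidean radius} $\rho$ appear in \ref{def:radius}, the functions $b_\epsilon$ in \ref{def:b}, the family $\mathcal A$ in \ref{pas:algebra}, the sets $T_A$, $N$, and $Z$ in \ref{def:thin}, and \emph{clusters} in \ref{def:cluster}.

\section{Almost Euclidean balls}

This section takes place in $X$. We show that small defect yields a chart (see \ref{lem:chart}), that the defect may be tested on most pairs of points (see \ref{lem:pairs}), and that it is controlled by a curvature integral (see \ref{lem:potential}). Finally, we propagate small defect along a geodesic (see \ref{lem:ray}).

\begin{definition} \label{def:radius}
For $x \in X$ and $0<r<\infty$, the \emph{defect} is
\[
	\theta(x,r) = r^{-1} \sup \{ d(\exp_x u, \exp_x v) - |u-v| : |u| \leq r,\ |v| \leq r \}.
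\]
The \emph{Euclidean radius} $\rho(x)$ is the supremum of all $r$ such that $\cball(x,r)$ admits a chart.
\end{definition}

\begin{remark} \label{rem:volume}
Both functions are $\Gamma$ invariant, and $\theta$ is continuous. The function $\rho$ is positive, and it is either $1$-Lipschitz or identically infinite. If $\cball(y,t)$ lies in the domain of a chart, then $\vol \cball(y,t) \leq 4^n \omega_n t^n$.
\end{remark}

\begin{lemma} \label{lem:chart}
Suppose $c_0 = (20 \sqrt n)^{-1}$, $\epsilon_0 = c_0^3$, and $\theta(x,r) \leq \epsilon_0$.

Then, $\cball(x,c_0r)$ admits a chart.
\end{lemma}

\begin{proof}
We assume $r=1$ and abbreviate $c=c_0$ and $q' = \exp_x^{-1} q$. Let $e_1,\ldots,e_n$ be an orthonormal basis of $T_xX$, and define $f = (f_1,\ldots,f_n)$ by $f_i = d(\exp_x e_i,\cdot)$. For $q \in \cball(x,3c)$, we have
\[
	0 \leq f_i(q) - |e_i-q'| \leq c^3, \qquad 0 \leq |e_i-q'| - 1 + \langle e_i,q' \rangle \leq |q'|^2,
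\]
and hence
\begin{equation} \label{eq:affine}
	0 \leq f_i(q) - 1 + \langle e_i,q' \rangle \leq 10c^2.
\end{equation}

Suppose $y,z \in \cball(x,c)$ and $\ell = d(y,z)>0$, so that $\ell \leq 2c$. Let $\sigma$ be the unit speed geodesic with $\sigma(0)=y$ and $\sigma(\ell)=z$, and let $u_\pm = \sigma(\pm 2c)' - y'$. Then,
\[
	2c-c^3 \leq |u_\pm| \leq 2c, \qquad |u_+-u_-| \geq 4c-c^3,
\]
so $|u_++u_-| \leq 3c^2$ by the parallelogram law. As $f_i \circ \sigma$ is convex, its difference quotient over $[0,\ell]$ lies between those over $[-2c,0]$ and $[0,2c]$. By \eqref{eq:affine}, each of the latter two differs from $-\langle e_i,u_+ \rangle/(2c)$ by at most $7c$. Therefore,
\[
	\left| \frac{f(z)-f(y)}{\ell} + \frac{u_+}{2c} \right| \leq 7c\sqrt n = \frac 7{20},
\]
whence $1/2 \leq |f(z)-f(y)|/\ell \leq 2$.
\end{proof}

\begin{remark}
This is a simple instance of the distance charts of \cite{BGP92}; for upper curvature bounds, see \cite{LN19}. The numbers $c_0$ and $\epsilon_0$ are fixed from now on.
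\end{remark}

\begin{lemma} \label{lem:pairs}
Suppose $0<\epsilon \leq 1$.

Then, there exists $\eta>0$, depending only on $n$ and $\epsilon$, with the following property. If $x \in X$, $r>0$, and independent uniformly distributed points $u$ and $v$ of the ball $\cball(0,r)$ in $T_xX$ satisfy
\begin{equation} \label{eq:pair}
	d(\exp_x u,\exp_x v) \leq |u-v| + \eta r
\end{equation}
with probability at least $1-\eta$, then $\theta(x,r/2) \leq \epsilon$.
\end{lemma}

\begin{proof}
We assume $r=1$ and let $a = \epsilon/60$. Choose an $a$-dense subset $\{w_1,\ldots,w_m\}$ of $\cball(0,3/4)$, with $m$ depending only on $n$ and $a$, and choose $0<\eta \leq a$ with $m^2 a^{-2n} \eta<1$. If the points $u_i \in \cball(w_i,a)$ are selected independently and uniformly, each pair $(u_i,u_j)$ violates \eqref{eq:pair} with probability at most $a^{-2n}\eta$. We may therefore fix them so that all pairs satisfy \eqref{eq:pair}. Let $y_i = \exp_x u_i$.

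Take a partition of unity $\phi_1,\ldots,\phi_m$ on $\cball(0,3/4)$ with $\phi_i = 0$ outside $\oball(w_i,2a)$, and let $F(w)$ be the centre of mass of the points $y_i$ with weights $\phi_i(w)$. If $\phi_i(w)>0$ and $\phi_j(w)>0$, then $d(y_i,y_j) \leq 7a$. Consequently, $\phi_i(w)>0$ implies $d(F(w),y_i) \leq 7a$, and $G = \exp_x^{-1} \circ F$ satisfies $|G(w)-w| \leq 10a$.

For $|u| \leq 1/2$, the map $w \mapsto u+w-G(w)$ sends $\cball(0,3/4)$ into itself and thus has a fixed point $w$. Then $\exp_x u = F(w)$, so some $i$ satisfies
\[
	|u-u_i| \leq d(\exp_x u,y_i) \leq 7a.
\]
For $|u| \leq 1/2$ and $|v| \leq 1/2$, we infer $d(\exp_x u,\exp_x v) \leq |u-v|+29a$. Hence, $\theta(x,1/2) \leq 58a \leq \epsilon$.
\end{proof}

\begin{lemma} \label{lem:potential}
Suppose $0<\epsilon \leq 1$.

Then, there exists $\zeta>0$, depending only on $n$ and $\epsilon$, such that
\[
	\int_{\cball(x,r)} \kappa(y)\, d(x,y)^{2-n} \ud y \leq \zeta \quad \text{implies} \quad \theta(x,r/2) \leq \epsilon.
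\]
\end{lemma}

\begin{proof}
We assume $r=1$. For a unit vector $v$ at $x$, let $Y$ solve the Jacobi equation $Y''+RY=0$ on $v^\perp$, in a parallel frame along $t \mapsto \exp_x tv$, with $Y(0)=0$ and $Y'(0)=\mathrm{id}$. Thus, $Y(t)/t$ is the restriction of $\mathrm D \exp_x (tv)$ to $v^\perp$, and $\det Y(t)$ is the volume density in polar coordinates. The $n-1$ singular values of $Y(t)$ are at least $t$, so
\[
	\|Y(t)\| \leq t^{2-n} \det Y(t).
\]
From $Y(t) = t\, \mathrm{id} - \int_0^t (t-s) R(s) Y(s) \ud s$, we obtain, for $0<t \leq 1$,
\[
	\|\mathrm D \exp_x(tv)\| \leq 1+g(v), \quad \text{where } g(v) = \int_0^1 \kappa(\exp_x sv)\, s^{2-n} \det Y(s) \ud s.
\]
The integral of $g$ over the unit sphere equals the integral in the statement.

Extend $g$ by homogeneity of degree zero. For almost all $u$ and $v$ in the unit ball, integration along the segment joining them gives
\[
	0 \leq d(\exp_x u,\exp_x v) - |u-v| \leq 2 \int_0^1 g((1-t)u+tv) \ud t.
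\]
If $u$ and $v$ are independent and uniformly distributed, then the law of $(1-t)u+tv$ is at most $2^n$ times the uniform one, because $\max\{t,1-t\} \geq 1/2$. The right hand side therefore has expectation at most $C\zeta$. If $C\zeta \leq \eta^2$, with $\eta$ from \ref{lem:pairs}, then Markov's inequality makes that lemma applicable.
\end{proof}

\begin{remark}
The averaging in the last paragraph is the Euclidean case of the segment inequality of \cite{CC96}.
\end{remark}

\begin{lemma} \label{lem:ray}
Suppose $k$ is a positive integer.

Then, there exists $0<\epsilon(k) \leq 1/5$, depending only on $k$, with the following property. If $r>0$, $v$ and $w$ are unit vectors at $x$, $|v-w| \leq 1/k$, and
\begin{equation} \label{eq:good}
	\theta \big( \exp_x (jrv/k), 5r/k \big) \leq \epsilon(k) \quad \text{for $j=0,\ldots,k$},
\end{equation}
then $d(\exp_x sv, \exp_x tw) \leq |sv-tw| + r/k^2$ for $s,t \in [0,r]$.
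\end{lemma}

\begin{proof}
We rescale so that $r=k$ and write $\epsilon = \epsilon(k)$, $\alpha = |v-w|$,
\[
	\sigma(t) = \exp_x tv, \quad \tau(t) = \exp_x tw, \quad q(j) = d(\sigma(j),\tau(j))^2.
\]
In this proof, the numbers $C$ are absolute.

First, we show that, if $0 \leq j \leq k$ and $q(j) \leq 4$, then
\begin{equation} \label{eq:third}
	|q(j+3)-3q(j+2)+3q(j+1)-q(j)| \leq C \epsilon^{1/2}.
\end{equation}
For $i = 0,1,2,3$, the points $\sigma(j+i)$ and $\tau(j+i)$ lie in $\cball(\sigma(j),5)$. Let $a_i$ and $b_i$ be their preimages under $\exp_{\sigma(j)}$. Then, $a_i$ is linear in $i$, whereas
\[
	|b_{i+1}-b_i| \leq 1, \qquad |b_{i+2}-b_i| \geq 2-5\epsilon
\]
whenever these are defined. By the parallelogram law, $|b_{i+2}-2b_{i+1}+b_i|^2 \leq 20\epsilon$. Thus, $b_i-a_i$ differs from an affine function of $i$ by at most $C\epsilon^{1/2}$. As $|b_i-a_i| \leq 8$ and $|q(j+i)-|b_i-a_i|^2| \leq C\epsilon$, the numbers $q(j+i)$ differ from a polynomial in $i$ of degree at most two by at most $C\epsilon^{1/2}$. This yields \eqref{eq:third}.

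Let $e(j) = q(j)-j^2\alpha^2$. Condition \eqref{eq:good} for $j=0$ gives $|e(i)| \leq C\epsilon$ for $i=0,1,2$, and $e$ has the same third differences as $q$. Summing \eqref{eq:third} three times, we find, for $j \leq k$,
\[
	|e(j)| \leq Ck^3 \epsilon^{1/2}, \quad \text{provided $q(i) \leq 4$ for all $i<j$}.
\]
We choose $\epsilon$ so that $Ck^3\epsilon^{1/2} \leq k^{-2}$. Since $j\alpha \leq 1$, induction shows that the proviso holds for every $j \leq k$. In particular, $D = q(k)^{1/2}$ satisfies $D/k \leq \alpha+k^{-2}$.

Finally, comparison for the triangle with vertices $x$, $\sigma(k)$, and $\tau(k)$ gives
\begin{align*}
	d(\sigma(s),\tau(t)) & \leq \big( (s-t)^2 + st D^2/k^2 \big)^{1/2} \\
	& \leq \big( (s-t)^2 + st\alpha^2 \big)^{1/2} + (st)^{1/2} k^{-2} \leq |sv-tw| + 1/k. \qedhere
\end{align*}
\end{proof}

\section{Integrability of the Euclidean radius}

Here, we prove Theorem~\ref{D} (see \ref{thm:radius}). It results from two inequalities for the volume of the set where the defect is large. The first improves the defect and costs curvature (see \ref{lem:improve}); the second enlarges the scale (see \ref{lem:ascend}).

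\begin{definition} \label{def:b}
For $\epsilon>0$ and $r>0$, we let $b_\epsilon(r) = \vol \{ x \in M : \theta(x,r)>\epsilon \}$.
\end{definition}

\begin{lemma} \label{lem:improve}
Suppose $0<\epsilon \leq 1$.

Then, there exist positive numbers $\delta$ and $\Delta$, depending only on $n$ and $\epsilon$, such that
\[
	b_\epsilon(r) \leq b_{\epsilon_0}(4r/c_0) + \Delta r^2 \int_{M \cap \{\kappa>\delta r^{-2}\}} \kappa \quad \text{for $r>0$}.
\]
\end{lemma}

\begin{proof}
Let $G$ be the set of all $x \in X$ with $\theta(x,4r/c_0) \leq \epsilon_0$ and $\theta(x,r)>\epsilon$. We need to estimate $\vol(G/\Gamma)$. For $x \in G$, the ball $\cball(x,4r)$ admits a chart by \ref{lem:chart}. Using \ref{rem:volume} and summing over dyadic annuli, we obtain a number $C_0$, depending only on $n$, such that
\begin{equation} \label{eq:kernel}
	\int_{\cball(y,2r)} d(y,z)^{2-n} \ud z \leq C_0 r^2 \quad \text{whenever $\cball(y,2r)$ meets $G$}.
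\end{equation}

Take $\zeta$ from \ref{lem:potential} and $\delta = \zeta/(2C_0)$. Let $\kappa'$ equal $\kappa$ where $\kappa>\delta r^{-2}$ and vanish elsewhere. By \ref{lem:potential} and by \eqref{eq:kernel} with $y=x$,
\[
	\int_{\cball(x,2r)} \kappa'(y)\, d(x,y)^{2-n} \ud y \geq \zeta - \delta C_0 = \zeta/2 \quad \text{for $x \in G$}.
\]
We integrate over $x \in G/\Gamma$. The result is an integral over the quotient of $X \times X$ by the diagonal action of $\Gamma$, so we may let $y$, instead of $x$, range over a fundamental domain. Together with \eqref{eq:kernel}, this gives
\[
	\frac \zeta 2 \vol(G/\Gamma) \leq \int_{X/\Gamma} \kappa'(y) \int_{G \cap \cball(y,2r)} d(x,y)^{2-n} \ud x \ud y \leq C_0 r^2 \int_M \kappa'. \qedhere
\]
\end{proof}

\begin{lemma} \label{lem:ascend}
There exist numbers $k_0$ and $C_1$, depending only on $n$, such that
\[
	b_{\epsilon_0}(r/2) \leq C_1 k^2\, b_{\epsilon(k)}(5r/k)
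\]
whenever $r>0$ and $k \geq k_0$ is an integer; here, $\epsilon(k)$ is as in \ref{lem:ray}.
\end{lemma}

\begin{proof}
We assume $r=1$. Let $\eta$ correspond to $\epsilon_0$ as in \ref{lem:pairs}, and let $u$ and $v$ be independent uniformly distributed points of the unit ball in $T_xX$. As $n \geq 2$, the segment joining them almost surely misses the origin. Hence, there exists $0<a \leq 1$, depending only on $n$, such that it meets $\cball(0,a)$ with probability at most $\eta/2$. Let $k \geq k_0 = 3/(a\eta)$, and choose an integer $m$ with $2k/a \leq m \leq 3k/a$.

We call a unit vector at $x$ \emph{bad} if it violates \eqref{eq:good}, and we denote the proportion of bad vectors at $x$ by $\beta(x)$. As the geodesic flow of $M$ preserves the Liouville measure,
\begin{equation} \label{eq:liouville}
	\int_M \beta \leq (k+1)\, b_{\epsilon(k)}(5/k).
\end{equation}

Let $w_i = u+(i/m)(v-u)$ for $i=0,\ldots,m$. By rotational symmetry, each $w_i/|w_i|$ is uniformly distributed on the unit sphere. With probability at least $1-\eta/2-m\beta(x)$, the segment therefore misses $\cball(0,a)$ and none of the vectors $w_i/|w_i|$ with $i<m$ is bad. In this event, consecutive directions differ by at most $2/(ma) \leq 1/k$. Applying \ref{lem:ray} to each pair $(w_i,w_{i+1})$ and summing, we obtain
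\[
	d(\exp_x u,\exp_x v) \leq |u-v| + m/k^2 \leq |u-v|+\eta.
\]
By \ref{lem:pairs}, the inequality $\theta(x,1/2)>\epsilon_0$ thus forces $\beta(x)>\eta/(2m)$. In view of \eqref{eq:liouville}, we may take $C_1 = 12/(a\eta)$.
\end{proof}

\begin{theorem} \label{thm:radius}
Suppose $M$ is a closed connected manifold of dimension $n \geq 2$ with $K \leq 0$, and $1<p<\infty$.

Then, with a number $C$ depending only on $n$ and $p$, we have
\[
	\int_M \rho^{-2p} \leq C \int_M \kappa^p.
\]
\end{theorem}

\begin{proof}
We abbreviate $b = b_{\epsilon_0}$ and $C_2 = 40/c_0$. As $p>1$, we may fix an integer $k \geq k_0$, depending only on $n$ and $p$, with $C_1k^2(C_2/k)^{2p} \leq 1/2$. Combining \ref{lem:ascend} with \ref{lem:improve} for $\epsilon = \epsilon(k)$, we obtain positive numbers $\delta$ and $\Delta$, depending only on $n$ and $p$, such that
\[
	b(r) \leq C_1k^2\, b_{\epsilon(k)}(10r/k) \leq C_1k^2\, b(C_2r/k) + \Delta r^2 \int_{M \cap \{\kappa>\delta r^{-2}\}} \kappa
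\]
for $r>0$. Since $M$ is compact, $b$ is bounded and vanishes near $0$. Therefore, $I = \int_0^\infty b(r) r^{-2p-1} \ud r$ is finite. Multiplying the inequality by $r^{-2p-1}$ and integrating, we find
\[
	I \leq \frac I2 + \Delta \int_{M \cap \{\kappa>0\}} \kappa \int_{(\delta/\kappa)^{1/2}}^\infty r^{1-2p} \ud r = \frac I2 + \frac{\Delta \delta^{1-p}}{2p-2} \int_M \kappa^p.
\]
By \ref{lem:chart}, we have $\vol (M \cap \{\rho<c_0r\}) \leq b(r)$, so $\int_M \rho^{-2p} \leq 2p\, c_0^{-2p} I$.
\end{proof}

\begin{remark} \label{rem:endpoint}
Truncating $\kappa$ and integrating over the scales is the usual way from weak to strong estimates for maximal functions. As there, the case $p=1$ must be excluded. Consider a flat surface of genus $9$ with a single cone point $o$, of angle $34\pi$, and smooth it within distance $s$ of $o$, retaining $K \leq 0$. Then, $\int_M \kappa$ is independent of $s$. On the other hand, \ref{rem:volume} gives $\rho(x) \leq 2d(x,o)$ whenever $d(x,o)/s$ is large, so $\int_M \rho^{-2} \to \infty$ as $s \to 0$.
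\end{remark}

\section{Thick and thin parts}

\emph{From now on, $n \geq 3$ and $M$ satisfies the Hypotheses.} After some algebra (see \ref{pas:algebra}) and the Margulis lemma at the scale $\rho$ (see \ref{lem:margulis}), we cover the thick part by balls whose number and radii are controlled by curvature integrals (see \ref{lem:cover}).

\begin{passage} \label{pas:algebra}
Let $\mathcal A$ be the family of centralisers of nontrivial elements of $\Gamma$. Its members are infinite cyclic, and $\Gamma$ is not cyclic because $H_n(M;\mathbf Z/2\mathbf Z) \neq 0$. We record three facts.
\begin{enumerate}
	\item \emph{If $1 \neq \gamma \in A \in \mathcal A$, then $A$ is the centraliser of $\gamma$.} Indeed, that centraliser contains $A$ and is commutative, so it centralises $A$ and is thus contained in $A$.
	\item \emph{Each $A \in \mathcal A$ is its own normaliser.} Indeed, if $\gamma \neq 1$ normalises $A$, then $\gamma^2$ centralises $A$. Hence $1 \neq \gamma^2 \in A$, and $\gamma \in A$ by (1).
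	\item \emph{Each nontrivial virtually nilpotent subgroup $G$ of $\Gamma$ lies in a member of $\mathcal A$.} Indeed, $G$ has a nontrivial normal nilpotent subgroup. This subgroup has nontrivial centre and therefore lies in some $A \in \mathcal A$. By (1), $G$ normalises $A$, and (2) applies.
\end{enumerate}
\end{passage}

\begin{lemma} \label{lem:margulis}
The function $\rho$ is finite, and there exists $0<\mu \leq 1$, depending only on $n$, such that, for each $x \in X$, the set $\{ \gamma : d_\gamma(x)<\mu\rho(x) \}$ lies in a member of $\mathcal A$.
\end{lemma}

\begin{proof}
We use the following theorem, see \cite[Corollary 1.15]{BGT12}. \emph{For each $L \geq 1$, there exists $\epsilon>0$ with this property: if every ball of radius $4$ in a metric space can be covered by $L$ balls of radius $1$, and a group of isometries acts so that only finitely many elements move a given point into a given bounded set, then the elements which move a given point by less than $\epsilon$ generate a virtually nilpotent group.}

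Suppose $r$ is finite and $0<r \leq \rho(x)$. We apply the theorem to the orbit $\Gamma x$ with the metric $5d/r$. This space is homogeneous, and $\cball(x,4r/5)$ admits a chart, so $L$ may be chosen to depend only on $n$. With $\mu = \min\{1,\epsilon/5\}$, the elements with $d_\gamma(x)<\mu r$ thus lie in a member of $\mathcal A$ by \ref{pas:algebra}\,(3). As $\Gamma$ is finitely generated and not cyclic, $r$ cannot be arbitrarily large. Hence $\rho(x)<\infty$, and we may take $r=\rho(x)$.
\end{proof}

\begin{definition} \label{def:thin}
For $x \in X$ and $A \in \mathcal A$, we let $r(x) = \mu\rho(x)/100$,
\[
	T_A = \{ x \in X : \text{$d_\gamma(x)<25\, r(x)$ for some $1 \neq \gamma \in A$} \}, \qquad N = X \setminus \bigcup_{A \in \mathcal A} T_A.
\]
We select a subset of $N/\Gamma$ which is maximal subject to the condition that the balls $\cball(z,r(z)/3)$ in $M$ about its points are pairwise disjoint. It is finite, and we denote its preimage in $X$ by $Z$.
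\end{definition}

\begin{lemma} \label{lem:cover}
The following five statements hold.
\begin{enumerate}
	\item \label{it:one} Each ball $\cball(x,10r(x))$ in $X$ meets $T_A$ for at most one $A \in \mathcal A$.
	\item \label{it:compact} If $T_A \neq \varnothing$, then the stabiliser of $T_A$ is $A$, the set $T_A/A$ is bounded in $X/A$, and $\varnothing \neq \partial T_A \subset N$. Moreover, $N \neq \varnothing$.
	\item \label{it:cover} The balls $\oball(z,r(z))$, $z \in Z$, cover $N$.
	\item \label{it:degree} Each of the balls $\cball(z,r(z))$, $z \in Z$, meets at most $C$ others.
	\item \label{it:sum} For $1<p<\infty$ and with $C$ depending only on $n$ and $p$, we have
	\[
		\sum_{z \in Z/\Gamma} r(z)^{n-2p} \leq C \int_M \kappa^p.
	\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $r$ is $1/100$-Lipschitz. If $d(x,y) \leq 10r(x)$ and $d_\gamma(y)<25r(y)$, then $d_\gamma(x)<48r(x)<\mu\rho(x)$. Thus, \ref{lem:margulis} and \ref{pas:algebra}\,(1) imply \eqref{it:one}.

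In particular, the open sets $T_A$ form a disjoint locally finite family, and $\partial T_A \subset N$. Suppose $T_A \neq \varnothing$. As $\gamma T_A = T_{\gamma A\gamma^{-1}}$, its stabiliser is $A$ by \ref{pas:algebra}\,(2). Hence $T_A \neq X$, and so $\partial T_A \neq \varnothing$. Choose a compact set $D$ with $\Gamma D = X$. Only finitely many translates $\gamma_1T_A,\ldots,\gamma_mT_A$ meet $D$, and it follows that $T_A \subset \bigcup_i A\gamma_i^{-1}D$. If all $T_A$ are empty, then $N=X$. This proves \eqref{it:compact}.

For $x \in N$, maximality provides $z \in Z$ with $d(x,z) \leq (r(x)+r(z))/3$. This implies $d(x,z)<r(z)$, and \eqref{it:cover} follows. If $z,z' \in Z$ and $\cball(z',r(z'))$ meets $\cball(z,r(z))$, then $r(z') \geq r(z)/2$ and $\cball(z',r(z')/3) \subset \cball(z,4r(z))$. The balls $\cball(z',r(z')/3)$, $z' \in Z$, are pairwise disjoint because $Z \subset N$, so \ref{rem:volume} yields \eqref{it:degree}.

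Finally, for $z \in Z$, the ball $\cball(z,r(z)/3)$ projects injectively to $M$, its volume is at least $\omega_n (r(z)/3)^n$, and $\rho \leq 200r(z)/\mu$ on it. Therefore, the sum in \eqref{it:sum} is at most $C \int_M \rho^{-2p}$, and we apply \ref{thm:radius}.
\end{proof}

\section{Homology}

We now derive Theorem~\ref{A} (see \ref{thm:homology}). The topology of the sets $T_A$ is unknown, but only their stabilisers enter the argument.

\begin{theorem} \label{thm:homology}
Suppose $n \geq 3$, $M$ satisfies the Hypotheses, and $F$ is a field.

Then, $\sum_k \dim H_k(M;F) \leq C\, \mathbf E(M)$, and $\Gamma$ is generated by at most $C\, \mathbf E(M)$ elements. If $n \geq 4$, then also $\sum_k \log \card \tors H_k(M;\mathbf Z) \leq C\, \mathbf E(M)$.
\end{theorem}

\begin{proof}
Let $\nu = \card (Z/\Gamma)$. By \ref{lem:cover}\,\eqref{it:sum} with $p=n/2$, we have $\nu \leq C\, \mathbf E(M)$.

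Let $P$ be the nerve of the locally finite open cover of $X$ by the balls $\oball(z,r(z))$, $z \in Z$, and the nonempty sets $T_A$. Let $P_0$ consist of the vertices corresponding to the sets $T_A$. Every simplex not belonging to $P_0$ has a vertex in $Z$. Its stabiliser preserves a finite nonempty subset of $Z$ and is therefore trivial. By \ref{lem:cover}\,\eqref{it:one}\,\eqref{it:degree}, there are at most $C\nu$ orbits of such simplices. By \ref{lem:cover}\,\eqref{it:one}--\eqref{it:cover}, the set $P_0$ consists of at most $\nu$ orbits, whose stabilisers are infinite cyclic.

A group acting without inversions on a connected graph is generated by one vertex stabiliser for each orbit of vertices together with at most one element for each orbit of edges. Applied to the $1$-skeleton of $P$, this bounds the number of generators of $\Gamma$.

An invariant partition of unity defines an equivariant map $\phi : X \to P$. Let
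\[
	W = (X \times P)/\Gamma, \qquad W_0 = (X \times P_0)/\Gamma.
\]
Then, $x \mapsto (x,\phi(x))$ induces a section of the projection $W \to M$. For each $\Gamma$ module $L$, the group $H_k(M;L)$ is thus a direct summand of $H_k(W;L)$. The space $W_0$ is homotopy equivalent to a disjoint union of at most $\nu$ circles. As $X$ is contractible and the simplicial chain complex $C_*(P,P_0)$ consists of free $\mathbf Z\Gamma$ modules, $H_*(W,W_0;L)$ is the homology of $C_*(P,P_0) \otimes_\Gamma L$. For $L=F$, the exact sequence of the pair now gives
\[
	\sum_k \dim H_k(M;F) \leq 2\nu + C\nu.
\]

Next, let $L$ be $\mathbf Z$, with either the trivial action or the action by the orientation character. The groups $C_k(P,P_0) \otimes_\Gamma L$ are free commutative of rank at most $C\nu$, and the columns of the boundary matrix from degree $k+1$ to degree $k$ have Euclidean norm at most $k+2$. The order of the torsion of the cokernel of an integer matrix divides each nonzero minor of maximal size. Hadamard's inequality therefore yields
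\[
	\card \tors H_k(W,W_0;L) \leq (k+2)^{C\nu}.
\]
For $k \geq 2$, we have $H_k(W_0;L)=0$, so $H_k(M;L)$ embeds into $H_k(W,W_0;L)$ and obeys the same bound. Lastly, $\tors H_1(M;\mathbf Z)$ is isomorphic to $\tors H^2(M;\mathbf Z)$. By Poincar\'e duality, this is the torsion of $H_{n-2}(M;L)$ for the orientation module $L$, which has been estimated if $n \geq 4$.
\end{proof}

\begin{remark}
The estimate of torsion by Hadamard's inequality is attributed to O.~Gabber. Its combination with a nerve of the thick part is the method of \cite{BGS20}.
\end{remark}

\section{Diameter}

The aim of this section is Theorem~\ref{C} (see \ref{thm:diameter}). We recall a classical property of spheres (see \ref{lem:mean}), study which sets can enclose a given point in a cyclic quotient of $X$ (see \ref{pas:quotient}--\ref{lem:single}), and apply the outcome to the boundary of the thin part (see \ref{lem:cluster}).

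\begin{lemma}[classical] \label{lem:mean}
Suppose $j \geq 2$, $o \in \mathbf S^j$, and $m : \mathbf S^j \times \mathbf S^j \to \mathbf S^j$ is continuous and symmetric.

Then, $m(\cdot,o)$ is not a homotopy equivalence.
\end{lemma}

\begin{proof}
The map $m(\cdot,o)$ factors through the map $i_j : u \mapsto \{u,o\}$ of $\mathbf S^j$ into its symmetric square $\mathrm{SP}^2\, \mathbf S^j$. Let $\eta_j \in \pi_{j+1}(\mathbf S^j)$ be the iterated suspension of the Hopf class; it is nonzero, see \cite[4.J, 4.L]{Hat02}. It suffices to show that $i_j$ annihilates $\eta_j$. For $j=2$, this holds as $\mathrm{SP}^2\, \mathbf S^2 = \mathbf{CP}^2$ and $\pi_3(\mathbf{CP}^2)=0$. The general case follows by induction, because $i_{j+1}$ is the composition of the reduced suspension of $i_j$ with the map $t \wedge \{u,v\} \mapsto \{t \wedge u, t \wedge v\}$.
\end{proof}

\begin{remark}
Obstructions of this kind go back to the study of means on topological spaces by G.~Aumann \cite{Aum44} and B.~Eckmann \cite{Eck54}.
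\end{remark}

\begin{passage} \label{pas:quotient}
Suppose $A \in \mathcal A$, $c$ is an axis of a generator of $A$, $Q = X/A$, and $h = \dist(\cdot,c)$, considered on both $X$ and $Q$. The normal exponential map identifies $Q$ with a Euclidean vector bundle of rank $n-1$ over a circle, in which $h$ is the norm. We say that a compact subset $S$ of $Q$ \emph{encloses} $x$ if $x$ lies in a bounded component of $Q \setminus S$.
\end{passage}

\begin{lemma} \label{lem:enclose}
Suppose $n \geq 4$, $Q$ is as in \ref{pas:quotient}, $\ell>0$, and a compact subset $S$ of $Q$ with $\diam S \leq \ell$ encloses $x$.

Then, $\dist(x,S) \leq 10\ell$.
\end{lemma}

\begin{proof}
Choose $q \in S$ and let $R = h(q)$, so that $|h-R| \leq \ell$ on $S$. Following a radial ray outwards from $x$, we must meet $S$. Hence,
\[
	\dist(x,S) \leq R+\ell-h(x),
\]
and we may assume $R>9\ell$. If some radial ray misses $S$, then its union with $\{h<R-\ell\}$ is an unbounded connected subset of $Q \setminus S$. In that case $h(x) \geq R-\ell$, and $\dist(x,S) \leq 2\ell$.

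It remains to exclude that every radial ray meets $S$. If so, each point of $Q \cap \{h=R\}$ lies within distance $2\ell$ of $q$. We lift $q$ to $X$, identify $\mathbf S^{n-2}$ with the unit normal sphere of $c$ at some point, and define
\[
	\iota : \mathbf S^{n-2} \to X \setminus c, \qquad \iota(u) = \exp(Ru).
\]
This is a homotopy equivalence. Finitely many of the balls $\oball(\alpha q,3\ell)$, $\alpha \in A$, cover its image. We take a finite partition of unity $\phi_\alpha$ on $\mathbf S^{n-2}$ such that $\phi_\alpha(u)>0$ implies $d(\iota(u),\alpha q)<3\ell$. Let $F(u,v)$ be the centre of mass of the measure
\[
	\sum_{\alpha,\beta \in A} \phi_\alpha(u)\, \phi_\beta(v)\, \delta_{\alpha\beta q}.
\]
Then, $F$ is continuous, and it is symmetric because $A$ is commutative.

If $\phi_\alpha(u)$, $\phi_\beta(v)$, and $\phi_\gamma(v)$ are positive, commutativity also gives
\[
	d(\alpha\beta q,\gamma\iota(u)) \leq d(\alpha\beta q,\alpha\gamma q) + d(\gamma\alpha q,\gamma\iota(u)) \leq 6\ell+3\ell.
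\]
Thus, $F(u,v) \in \cball(\gamma\iota(u),9\ell)$ for all $u$, whenever $\phi_\gamma(v)>0$. These convex balls miss $c$, as $R>9\ell$. Consequently, $F$ maps into $X \setminus c$, and $F(\cdot,v)$ is homotopic in $X \setminus c$, along geodesics, to the homotopy equivalence $\gamma \circ \iota$. Composing $F$ with a homotopy inverse of $\iota$, we contradict \ref{lem:mean} with $j=n-2$.
\end{proof}

\begin{lemma} \label{lem:single}
Suppose $Q$ is as in \ref{pas:quotient} and the union of finitely many pairwise disjoint compact subsets of $Q$ encloses $x$.

Then, one of these sets encloses $x$.
\end{lemma}

\begin{proof}
By induction, it suffices to treat two sets $S_1$ and $S_2$. Choose $t>0$ with $h<t$ on both. The set $\{h \geq t\}$ is connected, and its first homology maps onto that of $Q$. The Mayer--Vietoris sequence for the cover of $Q$ by $Q \setminus S_1$ and $Q \setminus S_2$ therefore shows that
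\[
	H_0(Q \setminus (S_1 \cup S_2)) \to H_0(Q \setminus S_1) \oplus H_0(Q \setminus S_2)
\]
is injective. We apply this to the nonzero class of $x-y$, where $h(y) \geq t$.
\end{proof}

\begin{definition} \label{def:cluster}
For $A \in \mathcal A$, let $Z_A$ consist of all $z \in Z$ such that $\cball(z,r(z))$ meets $T_A$. By \ref{lem:cover}\,\eqref{it:one}\,\eqref{it:compact}, the set $Z_A/A$ injects into $Z/\Gamma$, and nonconjugate members of $\mathcal A$ have disjoint images. A \emph{cluster} of $A$ is a connected component $S$ of the union of the finitely many balls $\cball(z,r(z))$ in $X/A$ with $z \in Z_A/A$. We let $\ell(S)$ be twice the sum of the radii of the balls constituting $S$. Thus, $S$ is compact and $\diam S \leq \ell(S)$.
\end{definition}

\begin{lemma} \label{lem:cluster}
Suppose $n \geq 4$, $A \in \mathcal A$, and $x \in T_A/A$.

Then, some cluster $S$ of $A$ contains or encloses $x$, and $\dist(x,S) \leq 10\, \ell(S)$.
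\end{lemma}

\begin{proof}
By \ref{lem:cover}\,\eqref{it:compact}\,\eqref{it:cover}, the open set $T_A/A$ is bounded and the clusters of $A$ cover its boundary. Their union therefore contains or encloses $x$. We apply \ref{lem:single} and \ref{lem:enclose}.
\end{proof}

\begin{theorem} \label{thm:diameter}
Suppose $n \geq 4$ and $M$ satisfies the Hypotheses.

Then,
\[
	\diam M \leq C \int_M \kappa^{(n-1)/2}.
\]
\end{theorem}

\begin{proof}
Select one member from each conjugacy class in $\mathcal A$. By \ref{lem:cover}\,\eqref{it:cover} and \ref{lem:cluster}, the manifold $M$ is covered by the balls $\cball(z,r(z))$, $z \in Z/\Gamma$, and the images of the closed $10\ell(S)$-neighbourhoods of the clusters $S$ of the selected groups. The diameters of these sets sum to at most
\[
	2 \sum_{z \in Z/\Gamma} r(z) + 21 \sum_S \ell(S) \leq 44 \sum_{z \in Z/\Gamma} r(z).
\]
This number bounds the Lebesgue measure of $f(M)$ for each $1$-Lipschitz function $f : M \to \mathbf R$. As $M$ is connected, $f(M)$ is an interval, so the number also bounds $\diam M$. We conclude by \ref{lem:cover}\,\eqref{it:sum} with $p=(n-1)/2>1$.
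\end{proof}

\begin{remark}
Bounding a diameter through balls whose radii are dominated by curvature integrals is the method of Topping \cite{Top05,Top08}. We use it in the form given by U.~Menne and C.~Scharrer \cite[3.1, 7.4]{MS}, where the image of a Lipschitz function is measured and no geodesic needs to be covered by such balls.
\end{remark}

\section{Finiteness}

To prove Theorem~\ref{B} (see \ref{thm:finiteness}), we normalise the metric by its Margulis constant (see \ref{def:lambda}) and show that total curvature then bounds volume (see \ref{lem:volume}). The remaining count is of a familiar kind (see \ref{lem:count}). We end with Corollary~\ref{cor1} (see \ref{cor:four}) and an example (see \ref{ex:spike}).

\begin{definition} \label{def:lambda}
We let $\lambda(M)$ be the least value of $\max\{d_\alpha(x),d_\beta(x)\}$ for $x \in X$ and noncommuting $\alpha,\beta \in \Gamma$. Such pairs exist by \ref{pas:algebra}. The least value is attained and positive because the action is free, proper, and cocompact.
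\end{definition}

\begin{lemma} \label{lem:volume}
Suppose $n \geq 4$, $M$ satisfies the Hypotheses, $\lambda(M)=1$, and $\mathbf E(M) \leq E$.

Then, $\diam M$ and $\vol M$ are bounded by a number depending only on $n$ and $E$.
\end{lemma}

\begin{proof}
Let $o \in M$ be the image of a point at which $\lambda(M)$ is attained, and let $f = d(o,\cdot)$ on $M$; we also consider $f$ on the coverings of $M$. By \ref{lem:margulis}, we have $\mu\rho(o) \leq 1$, so
\begin{equation} \label{eq:growth}
	100\, r = \mu\rho \leq 1+f.
\end{equation}
Let $\nu = \card(Z/\Gamma)$ and $\Lambda = \nu+4$, and recall $1 \leq \nu \leq CE$ from \ref{lem:cover}. For some $i \in \{0,\ldots,\nu\}$ and $t = \Lambda^{2i}$, no $z \in Z$ satisfies $t \leq f(z)<\Lambda^2t$. We call the ball $\cball(z,r(z))$ \emph{inner} if $f(z)<t$, and \emph{outer} otherwise. By \eqref{eq:growth}, inner balls have radius at most $t/50$ and lie in $\{f \leq 2t\}$, whereas outer balls lie in $\{f>\Lambda t\}$.

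We assert that $f<\Lambda t$ everywhere. Otherwise, some $x \in X$ satisfies $f(x) = \Lambda t$. This point lies in none of the balls, so it belongs to some $T_A$. Let $S$ be a cluster which \ref{lem:cluster} provides for the image of $x$ in $Q=X/A$; it encloses this image. Being connected, $S$ consists of inner balls only or of outer balls only. In the first case, $\ell(S) \leq \nu t/25$, and we obtain the contradiction
\[
	\Lambda t = f(x) \leq 2t+10\, \ell(S)<\Lambda t.
\]

In the second case, $f>\Lambda t$ on $S$. Lifting a shortest geodesic of $M$, we join $x$ within $\{f \leq \Lambda t\}$ to a lift $y$ of $o$. Two noncommuting elements move $y$ by at most $1$, and one of them, say $\alpha$, does not belong to $A$. On the union of the segments joining $\alpha^j y$ to $\alpha^{j+1}y$ for $j \in \mathbf Z$, we have $f \leq 1$. Hence, the images in $Q$ of all points $\alpha^j y$ lie in the same bounded component of $Q \setminus S$ as that of $x$. As the action is proper, the cosets $A\alpha^j$ are finite in number. A nontrivial power of $\alpha$ then lies in $A$, and $\alpha \in A$ by \ref{pas:algebra}\,(1). This contradiction proves the assertion.

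Thus, $f<\Lambda^{2\nu+1}$, which bounds $\diam M$ and, by \eqref{eq:growth}, also $\sup \rho$. Finally, \ref{thm:radius} yields
\[
	\vol M \leq (\sup \rho)^n \int_M \rho^{-n} \leq C (\sup \rho)^n E. \qedhere
\]
\end{proof}

\begin{lemma} \label{lem:count}
Suppose $n \geq 4$ and $V<\infty$.

Then, up to isomorphism, only finitely many groups occur as fundamental groups of $n$ dimensional manifolds $M$ satisfying the Hypotheses, $\lambda(M)=1$, and $\vol M \leq V$.
\end{lemma}

\begin{proof}
For $0<s \leq 1/2$ and $A \in \mathcal A$, let $U_A$ be the union of the sets $\{d_\gamma<s\}$ for $1 \neq \gamma \in A$, and let $M_s$ be the image in $M$ of $X \setminus \bigcup_A U_A$.

First, we show that $M_s$ is path-connected and that $\pi_1(M_s) \to \Gamma$ is an isomorphism. Since $\lambda(M)=1$, the sets $U_A$ have mutual distances at least $1/4$. As in the proof of \ref{lem:cover}\,\eqref{it:compact}, the nonempty ones form finitely many $\Gamma$ orbits, each has stabiliser $A$, and $U_A/A$ is bounded. Such a set $U_A$ contains an axis $c$ of a generator of $A$; we choose these axes equivariantly. Only finitely many $\gamma \in A \setminus \{1\}$ satisfy $\min d_\gamma<s$. For each of them and along each radial ray, the convex function $d_\gamma$ starts below $s$ and, as $U_A/A$ is bounded, reaches $s$. It does so exactly once and with positive derivative. Hence, $U_A$ meets each radial ray in an initial segment whose length depends continuously on the ray. Moving outwards along radial rays therefore defines a deformation retraction onto $M_s$ of the complement in $M$ of finitely many disjoint embedded circles. These have codimension $n-1 \geq 3$, so their removal affects neither path-connectedness nor the fundamental group.

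Next, let $Y_2$ be a maximal subset of $M_{1/4}$ whose points have mutual distances at least $1/100$. The injectivity radius on $M_{1/4}$ is at least $1/8$, so $\card Y_2 \leq 200^n V/\omega_n$. Let $Y_1$ consist of those $y \in Y_2$ for which $\oball(y,1/100)$ meets $M_{1/2}$, and let $O_i$ be the union of the balls $\oball(y,1/100)$ with $y \in Y_i$. Then,
\[
	M_{1/2} \subset O_1 \subset M_{1/4} \subset O_2,
\]
and all four sets are path-connected. By the preceding paragraph, $\pi_1(O_1) \to \pi_1(M_{1/4})$ is surjective and $\pi_1(M_{1/4}) \to \pi_1(O_2)$ is injective. Consequently, $\Gamma$ is isomorphic to the image of $\pi_1(O_1) \to \pi_1(O_2)$.

Every nonempty intersection of these balls lifts to an intersection of balls in $X$ and is thus contractible. By the nerve theorem, which is natural with respect to subfamilies (see \cite[4.G]{Hat02} and \cite[\S\,2.2]{BGS20}), the image in question is determined by the pair of nerves belonging to $Y_1 \subset Y_2$. There are only finitely many simplicial pairs with a bounded number of vertices.
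\end{proof}

\begin{remark}
Counting fundamental groups through nerves of the thick part follows \cite{BGLM02,BGS20}. The use of two thresholds avoids the lower curvature bound needed there.
\end{remark}

\begin{theorem} \label{thm:finiteness}
Suppose $n \geq 4$ and $E<\infty$.

Then, the $n$ dimensional manifolds $M$ satisfying the Hypotheses and $\mathbf E(M) \leq E$ fall into finitely many homotopy types and, if $n \geq 5$, into finitely many diffeomorphism types.
\end{theorem}

\begin{proof}
As $\mathbf E$ is scale invariant, we may assume $\lambda(M)=1$. By \ref{lem:volume} and \ref{lem:count}, only finitely many fundamental groups occur, and the fundamental group determines the homotopy type of the aspherical manifold $M$. For $n \geq 5$, homotopy equivalent closed nonpositively curved manifolds are homeomorphic by \cite{FJ93}, and a closed topological manifold carries only finitely many smooth structures up to diffeomorphism by \cite{KS77}.
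\end{proof}

\begin{corollary} \label{cor:four}
Suppose $\chi$ is an integer and $1 \leq \Lambda<\infty$.

Then, the closed connected four-manifolds with Euler characteristic $\chi$, $K<0$, and $\max |K| \leq \Lambda \min |K|$ at each point fall into finitely many homotopy types.
\end{corollary}

\begin{proof}
By J.~Milnor's computation, published in \cite{Che55}, each point has an orthonormal frame in which the Chern--Gauss--Bonnet integrand equals
\[
	(4\pi^2)^{-1} \big( K_{12}K_{34}+K_{13}K_{24}+K_{14}K_{23}+R_{1234}^2+R_{1342}^2+R_{1423}^2 \big).
\]
This is at least $3(4\pi^2)^{-1} (\min |K|)^2$, whereas $\kappa \leq 12\Lambda \min |K|$. Therefore, $\mathbf E(M) \leq 192\pi^2\Lambda^2\chi$, and \ref{thm:finiteness} applies.
\end{proof}

\begin{example} \label{ex:spike}
The quantity $(\sup |K|)^{n/2} \vol M$ is not bounded in terms of $\mathbf E(M)$, even on a fixed manifold. Let $\psi \geq 0$ be a smooth convex function which vanishes on $[0,1]$ and has derivative $1$ on $[2,\infty)$. On an embedded ball in a closed hyperbolic manifold, we replace the metric by
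\[
	\mathrm dt^2 + \big( \sinh t + s^2 \psi(t/s)\, \xi(t) \big)^2 g_{\mathbf S^{n-1}},
\]
where $\xi$ is a fixed smooth cut-off function equal to $1$ near $0$. For small $s>0$, the curvature stays negative. It is unchanged for $t \leq s$ and changes by $O(s/t^2)$ for $t \geq s$, and $\sup |K|$ has order $1/s$. As $s \to 0$, volume and total curvature converge to their hyperbolic values.
\end{example}

\end{document}
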